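# Modular invariance of characters for completely rational conformal nets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the characters of every completely rational conformal net converge and transform under $\tau\mapsto-1/\tau$ by the $S$-matrix of the braiding. This settles the modularity conjecture for conformal nets. The Kac–Wakimoto formula, Cardy's formula and the rationality of the central charge follow. The proof uses fragmentation of diffeomorphisms to carry a two-interval modular flow into every sector with no ambiguity of phase.

## 1. Introduction

Let $(\mathcal A,U,\Omega)$ be an irreducible, diffeomorphism covariant conformal net on a Hilbert space $H$, with central charge $c>0$. It is *completely rational* if it is split, strongly additive, and has finite two-interval index $\mu$. It then has finitely many irreducible sectors $j$, with $j=0$ the vacuum, and they generate a modular tensor category [KLM].

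Write $d_j$ for the dimensions, $N_{jl}^n$ for the fusion coefficients, and $\theta_j$ for the scalar $e^{2\pi iL_0}$ in sector $j$. Rehren's matrix and the characters are

$$S_{jl}=\frac1{\sqrt\mu}\sum_nN_{jl}^n\,d_n\frac{\theta_j\theta_l}{\theta_n},\qquad \chi_j(\tau)=\operatorname{Tr}_j e^{2\pi i\tau(L_0-c/24)}.$$

We also put $Z_j(\beta)=\operatorname{Tr}_je^{-\beta L_0}\in(0,\infty]$.

**Theorem.** *For every completely rational conformal net, all characters converge absolutely for $\operatorname{Im}\tau>0$, and*

$$\chi_j(-1/\tau)=\sum_lS_{jl}\,\chi_l(\tau).$$

**Corollary.** *For every completely rational conformal net:*

1. *$Z_j(\beta)\sim d_j\mu^{-1/2}e^{\pi^2c/(6\beta)}$ as $\beta\downarrow0$. In particular $Z_j(\beta)/Z_0(\beta)\to d_j$.*
2. *$e^{2\pi ic/8}=\mu^{-1/2}\sum_jd_j^2\theta_j$, and $c$ is rational.*
3. *If $\mu=1$, then $c\in8\mathbb Z$ and $\eta^c\chi_0$ is a modular form of weight $c/2$ for $SL_2(\mathbb Z)$, where $\eta$ is Dedekind's function.*

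### Previous results

The conjecture goes back to Gabbiani and Fröhlich [GF] and is Conjecture 9.1 of Kawahigashi's ICM address [Ka]. Kawahigashi and Longo [KL] derived the asymptotics in the Corollary under the assumption of modularity. They also showed that modularity passes to irreducible local extensions.

Modularity was known for nets whose sectors and braiding have been identified with those of a strongly rational vertex operator algebra, as in [Gu]. There it follows from the theorems of Zhu [Zh] and Huang [Hu]. Henriques and Tener attach a vertex operator algebra to every net [HT1], but complete rationality is not known to imply Zhu's hypotheses. We neither use nor prove that implication.

For general nets, Henriques and Tener recently proved convergence of the vacuum character [HT2], and we use this. Bartels, Douglas and Henriques [BDH] constructed mapping class group representations from nets of finite index. To my knowledge, the transformation law was open even for $\mu=1$.

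### Method

Adamo, Giorgetti and Tanimoto [AGT] cut a diffeomorphism into localized pieces, apply a representation of the net to each piece, and multiply the results. This gives a representation of the Virasoro group with exactly the vacuum cocycle, natural with respect to intertwiners. Earlier forms of the idea appear in [DFK, He, Gu].

We apply it to a flow with four fixed points, which is a modular flow for two intervals. Continuing this flow to imaginary time exchanges two reparametrized vacua. Each character is a noncommutative $L^2$-norm built from one of these vacua. The $S$-transformation then becomes the identity

$$\|YX^*\|_2^2=\operatorname{tr}(X^*X\,Y^*Y),\qquad X,Y\in L^4.$$

Several ingredients have precedents. Geometric modular flows for several intervals appear in [KL, LMR]. The normalization in Lemma 2 is related to work on relative entropy and the global index [Xu, MI]. The link between two-interval Rényi entropy and modular invariance is known in physics [BCKLM]. Liu and Xu [LX] identify $S$ categorically as a Fourier transform for the two-interval subfactor.

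## 2. Conventions and quoted results

Inner products are linear in the second variable. We identify $S^1$ with $\mathbb R\cup\{\infty\}$, and write $\omega_I$ for the vacuum state on $\mathcal A(I)$. The stress tensor $T(f)=\sum\hat f_nL_n$ is normalized so that $e^{itT(f)}$ implements the flow $\operatorname{Exp}(tf)$ and $\langle\Omega,T(f)\Omega\rangle=0$.

Let $\delta_I$ be the Möbius vector field that corresponds to $x\partial_x$ when $I$ is mapped to $(0,\infty)$. We use Haag duality, the Reeh–Schlieder and Bisognano–Wichmann theorems, and the fact that the only eigenvectors of $T(\delta_I)$ are the multiples of $\Omega$ [GF, GL].

### Modular theory

All states below are faithful and normal. For states $\alpha$ on a von Neumann algebra $P$ and $\alpha'$ on $P'$, let $d\alpha/d\alpha'$ be Connes' spatial derivative. Its imaginary powers implement the modular group of $\alpha$ and the reversed modular group of $\alpha'$. Its inverse is $d\alpha'/d\alpha$, and

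$$(d\alpha_1/d\alpha')^{it}=(\alpha_1:\alpha)_t\,(d\alpha/d\alpha')^{it},$$

where $(\alpha_1:\alpha)_t$ is the Connes cocycle.

We use Haagerup's $L^p$-spaces [Te] and identify states with their densities in $L^1$. Two states on $P$ define a pre-Hilbert norm

$$\|x\|_{\alpha_1,\alpha_2}=\|\alpha_1^{1/4}x\,\alpha_2^{1/4}\|_2=\|x^*\|_{\alpha_2,\alpha_1}.$$

The dual norm of a linear functional, possibly infinite, is denoted in the same way. If a cyclic and separating vector $\zeta$ induces $\alpha_2$ on $P$ and $\alpha'$ on $P'$, then

$$\|x\|_{\alpha_1,\alpha_2}=\|(d\alpha_1/d\alpha')^{1/4}x\zeta\|.\tag{1}$$

### Four intervals

Let $\mathcal A$ be completely rational. Remove four points from $S^1$, leaving intervals $I_1,\dots,I_4$ in positive order. By the split property,

$$N:=\mathcal A(I_1)\vee\mathcal A(I_3)\cong\mathcal A(I_1)\otimes\mathcal A(I_3),\qquad M:=\mathcal A(I_2)\vee\mathcal A(I_4)\cong\mathcal A(I_2)\otimes\mathcal A(I_4).$$

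Strong additivity gives $N\vee M=B(H)$. So $M\subset N'$ is irreducible of index $\mu$, and there is a unique normal conditional expectation $E:N'\to M$.

Strong additivity also implies that local intertwiners of DHR endomorphisms are global. Hence an irreducible $\sigma$ localized in $I$ has a unique normal unital completely positive left inverse $\Phi_\sigma$ on $\mathcal A(I)$, and $\Phi_\sigma$ is faithful.

For each sector $j$, choose endomorphisms $\sigma_j,\rho_j$ of class $j$ and $\bar\sigma_j,\bar\rho_j$ of the conjugate class. Take $\sigma_j,\rho_j,\bar\sigma_j,\bar\rho_j$ to be localized in compact subintervals of $I_1,I_2,I_3,I_4$ respectively. We compose them on the line obtained by cutting the circle between $I_4$ and $I_1$. Choose isometries

$$W_j\in\operatorname{Hom}(\mathrm{id},\sigma_j\bar\sigma_j)\subset M',\qquad V_j\in\operatorname{Hom}(\mathrm{id},\rho_j\bar\rho_j)\subset N'.$$

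For $j=0$ all these choices are the identity. As a representation of $\mathcal A$, the product $\sigma_j\bar\sigma_j$ agrees with each factor on intervals disjoint from the localization of the other. In particular,

$$W_jx=\sigma_j(x)W_j\quad(x\in\mathcal A(I_3')),\qquad W_jx=\bar\sigma_j(x)W_j\quad(x\in\mathcal A(I_1')).\tag{2}$$

The same holds for $V_j$, with the intervals shifted by one.

### Quoted results

**(R1) Transport by fragmentation** ([AGT, §§4–5]; also [Gu, Theorem 2.2]). The representation $U$ lifts to a unitary representation $\tilde U$ of the simply connected Virasoro group. Each representation $\Pi$ of $\mathcal A$ is covariant under a positive-energy unitary representation $\tilde U_\Pi$ of this group, with $\tilde U_\Pi(\gamma)=\Pi_I(\tilde U(\gamma))$ for $\gamma$ localized in $I$. Such elements generate the group, so intertwiners of net representations intertwine the $\tilde U_\Pi$. We write $T_\Pi(f)$ for the generator corresponding to $T(f)$.

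**(R2) Longo's formula** [Lo]. Let $\sigma$ be irreducible of finite dimension $d_\sigma$ and localized in $I$. Put $\Delta^\sigma_I=e^{-2\pi T_\sigma(\delta_I)}$. Then

$$d(\omega_I\circ\Phi_\sigma)/d\omega_{I'}=d_\sigma^{-1}\Delta_I^\sigma.$$

**(R3)** [BDL, Theorem 2.3 and Proposition 3.1]. For $I=(-1,1)\subset J=(-R,R)$, the operator $(\Delta^\sigma_J)^{1/4}(\Delta^\sigma_I)^{-1/4}$ is defined and bounded on a core of $(\Delta_I^\sigma)^{-1/4}$, hence on its whole domain. Its closure is $R^{-L_0}$ multiplied on each side by a unitary.

**(R4) Low regularity.** For a real vector field with $\|g\|_{3/2}:=\sum(1+|n|^{3/2})|\hat g_n|<\infty$, the operator $T(g)$ is essentially self-adjoint on finite-energy vectors. Convergence in this norm implies strong resolvent convergence [CW]. For $s>3$, $U$ extends to a continuous projective representation of the topological group of diffeomorphisms of Sobolev class $H^s$ [CDIT].

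**(R5)** [HT2, Theorem B]. $Z_0(\beta)<\infty$ for all $\beta>0$.

**(R6)** [KLM]. $N'=\sum_lMV_l$.

**(R7)** [Re, GL, KLM]. The braiding $\varepsilon$ satisfies

$$\Phi_{\sigma_j}\big(\varepsilon(\rho_l,\sigma_j)\varepsilon(\sigma_j,\rho_l)\big)=\lambda_{jl}1,$$

where the matrix $(d_jd_l\lambda_{jl})$ is $\sqrt\mu\,S$ or its complex conjugate, according to the orientation convention. Moreover,

$$\big(S\operatorname{diag}(\theta)\big)^3=\Big(\mu^{-1/2}\sum_jd_j^2\theta_j\Big)S^2.$$

**(R8)** [DX]. The $E_8$ lattice net is completely rational, with $c=8$ and $\mu=1$. Its character is $E_4/\eta^8$, which is invariant under $\tau\mapsto-1/\tau$.

## 3. Universal constants

Call a real quantity *universal* if it equals $c$ times a number that depends only on the vector fields and diffeomorphisms involved, and not on the net.

Let $\mathcal D$ be the group of orientation-preserving diffeomorphisms of class $H^{13/4}$. It contains every such diffeomorphism that is $C^2$ and piecewise smooth.

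**Lemma 1.** *The following hold in every conformal net.*

(a) *For $\gamma\in\mathcal D$ and smooth $f$, the operator $U(\gamma)T(f)U(\gamma)^*$ equals $T(\gamma_*f)$ plus a universal constant.*

(b) *If $\gamma\in\mathcal D$ agrees on $I$ with a smooth diffeomorphism $\gamma_0$, then $\operatorname{Ad}U(\gamma)=\operatorname{Ad}U(\gamma_0)$ on $\mathcal A(I)$.*

(c) *If $g$ is real and $\|g\|_{3/2}<\infty$, then $\log\|e^{T(g)}\Omega\|=c\Lambda(g)$, where $\Lambda(g)\in[0,\infty]$ is independent of the net.*

*Proof.* (a) For smooth $\gamma$ this is the usual transformation law [FH]. The constant is a fixed multiple of $c$ times the integral of $f$ against the Schwarzian derivative of $\gamma$.

In general, take smooth $\gamma_n\to\gamma$ in $\mathcal D$. The Schwarzian integrals converge. Also $(\gamma_n)_*f=(f\circ\gamma_n^{-1})/(\gamma_n^{-1})'$ converges in $H^{9/4}$, hence in $\|\cdot\|_{3/2}$. By (R4) we may pass to the limit in the exponentiated identity.

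(b) Mollify $\gamma_0^{-1}\gamma$ with an even kernel. This gives smooth approximants in $\mathcal D$ that are eventually the identity on any given compact subinterval of $I$. The algebras of these subintervals generate $\mathcal A(I)$.

(c) The vector $\Omega$ generates the irreducible vacuum Virasoro module, which reduces $T(g)$. So the left side is a function $\ell(c)$ of the central charge alone. It is nonnegative by Jensen's inequality, and additive by taking tensor products of nets.

Every real number $\ge1$ is the central charge of a Virasoro net. Hence, if $m,n$ are positive integers with $mc+1\le nc'$, then

$$n\ell(c')=m\ell(c)+\ell(nc'-mc)\ge m\ell(c).$$

Letting $n/m\to c/c'$ gives $\ell(c')/c'\ge\ell(c)/c$. By symmetry, equality holds. ∎

From now on $\mathcal A$ is completely rational.

## 4. A modular flow with four fixed points

Call a smooth real vector field $f$ *admissible* if it has exactly four zeros and equals $\pm r\partial_r$ in a smooth coordinate near each of them. Label the complementary intervals so that $f>0$ on $I_1,I_3$ and $f<0$ on $I_2,I_4$.

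The flow identifies $(I_k,|f|)$ with $((0,\infty),x\partial_x)$. Near the endpoints, $x$ is a constant multiple of $|r|^{\pm1}$, so this identification extends to a smooth diffeomorphism of the circle. Thus there are smooth $\gamma$ with $\gamma_*|f|=\delta_{\gamma I_k}$ on $\gamma I_k$. Any two differ on $I_k$ by a Möbius map. Therefore

$$\omega_k^f=\omega_{\gamma I_k}\circ\operatorname{Ad}U(\gamma)$$

is a well-defined state on $\mathcal A(I_k)$. Set

$$\varphi=\omega_1^f\otimes\omega_3^f,\qquad\psi=\omega_2^f\otimes\omega_4^f,\qquad\hat\psi=\psi\circ E,\qquad D=D_f=d\varphi/d\hat\psi.$$

By the Bisognano–Wichmann theorem, $D^{it}$ and $e^{-2\pi itT(f)}$ implement the same automorphisms of $N$ and of $M$. Since $N\vee M=B(H)$, there is a real number $\kappa(f)$ with

$$D=e^{\kappa(f)}e^{-2\pi T(f)}.\tag{3}$$

**Lemma 2.** *The quantity $\kappa(f)-\frac12\log\mu$ is universal.*

*Proof.* We follow $\kappa$ through three operations.

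*Change of sign.* Let $E':M'\to N$ be the conditional expectation. Its dual operator-valued weight is $\mu E$ [Ko], so $d(\varphi\circ E')/d\psi=\mu^{-1}D_f$. The left side is $D_{-f}^{-1}$. Hence $\kappa(f)+\kappa(-f)=\log\mu$.

*Change of coordinate.* For smooth $\gamma$ we have $U(\gamma)D_fU(\gamma)^*=D_{\gamma_*f}$. By Lemma 1(a), $\kappa(\gamma_*f)-\kappa(f)$ is universal. It vanishes when $\gamma$ is a rotation.

*Local modification.* Suppose $f$ and $f+g$ are admissible, with $g$ compactly supported in one $I_k$. We show that $\kappa(f+g)-\kappa(f)$ is universal. By the first two operations we may assume that $k=1$ and that $f=\delta:=\delta_{I_1}$ on $I_1$.

Put $\alpha=\omega_1^{f+g}$. The argument for (3) gives

$$d\alpha/d\omega_{I_1'}=e^{\kappa'}e^{-2\pi T(\delta+g)}$$

for some real $\kappa'$. Since $\|(d\alpha/d\omega_{I_1'})^{1/2}\Omega\|^2=\alpha(1)=1$, Lemma 1(c) shows that $\kappa'$ is universal. Next,

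$$D_{f+g}^{it}D_f^{-it}=(\alpha:\omega_{I_1})_t=e^{i\kappa't}e^{-2\pi itT(\delta+g)}e^{2\pi itT(\delta)}.$$

Trotter's formula gives

$$e^{isT(f+g)}e^{-isT(f)}=\lim_{n\to\infty}\prod_{p=1}^n\operatorname{Ad}e^{ipsT(f)/n}\big(e^{isT(g)/n}\big).$$

The right side is unchanged if $f$ is replaced by $\delta$, because $e^{isT(g)/n}\in\mathcal A(I_1)$. Comparing with (3), we get $\kappa(f+g)-\kappa(f)=\kappa'$.

Finally, $f_0=\frac12\sin(2\theta)\partial_\theta$ is admissible, and rotation by $\pi/2$ sends it to $-f_0$. So $\kappa(f_0)=\frac12\log\mu$. After a change of coordinate, any admissible $f$ agrees with $f_0$ near its zeros. Four local modifications then turn it into $f_0$. ∎

We now carry the flow into the sectors. Define

$$\varphi_j=\varphi\circ(\Phi_{\sigma_j}\otimes\Phi_{\bar\sigma_j}),\qquad\psi_j=\psi\circ(\Phi_{\rho_j}\otimes\Phi_{\bar\rho_j}),\qquad D_j=d\varphi_j/d\hat\psi.$$

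**Lemma 3.** *For all real $t$,*

$$D_j^{it}W_j=d_j^{-2it}\,W_jD^{it},\tag{4}$$

$$D^{-it}V_jD^{it}=d_j^{-2it}\,(\psi:\psi_j)_t\,V_j.\tag{5}$$

*Proof.* Put $\Pi=\sigma_j\bar\sigma_j$, and let $K_1\subset I_1$ and $K_3\subset I_3$ be the compact localization intervals. For $k=1,3$, choose a smooth cutoff $e_k$ supported in $I_k$ and equal to $1$ near $K_k$. Put $\gamma_k=\operatorname{Exp}(te_kf)$.

For small $t$ we have a fragmentation

$$\operatorname{Exp}(tf)=\gamma_1\gamma_3\gamma',$$

where $\gamma'$ is the identity near $K_1\cup K_3$. Thus $\gamma'$ is a product of two diffeomorphisms, each supported in an interval on which $\Pi$ is the vacuum representation. All factors are close to the identity, so the fragmentation also holds in the universal cover.

Apply (R1). The central scalars and the contribution of $\gamma'$ are the same in $\Pi$ as in the vacuum, so they cancel:

$$e^{itT_\Pi(f)}e^{-itT(f)}=z_1(t)z_3(t),$$

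$$z_1(t)=\sigma_j(U(\gamma_1))U(\gamma_1)^*,\qquad z_3(t)=\bar\sigma_j(U(\gamma_3))U(\gamma_3)^*.$$

The factor $z_1$ depends only on $\sigma_j$ and $f|_{I_1}$. To compute it, conjugate both by a smooth diffeomorphism so that $f=\delta_{I_1}$ on $I_1$. The same fragmentation, applied to $\delta_{I_1}$ and $\sigma_j$, then gives

$$z_1(t)=e^{itT_{\sigma_j}(\delta_{I_1})}e^{-itT(\delta_{I_1})}.$$

Using (R2) and undoing the conjugation, we obtain

$$z_1(-2\pi t)=d_j^{it}\,(\omega_1^f\circ\Phi_{\sigma_j}:\omega_1^f)_t.$$

The same argument applies to $z_3$. Hence

$$e^{-2\pi itT_\Pi(f)}=d_j^{2it}(\varphi_j:\varphi)_t\,e^{-2\pi itT(f)}=d_j^{2it}e^{-i\kappa(f)t}D_j^{it}$$

for small $t$. The first and last expressions are one-parameter groups, so this holds for all $t$.

By (R1), $W_je^{itT(f)}=e^{itT_\Pi(f)}W_j$, and (4) follows. Applying the result to $-f$ gives $V_jD^{-it}=d_j^{2it}(\psi_j:\psi)_tD^{-it}V_j$, which is (5). ∎

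## 5. Braiding and characters in terms of the isometries

Any isometry $W_j$ satisfying (2) implements the left inverses:

$$W_j^*xW_j=\begin{cases}\Phi_{\sigma_j}(x),&x\in\mathcal A(I_3'),\\ \Phi_{\bar\sigma_j}(x),&x\in\mathcal A(I_3).\end{cases}\tag{6}$$

Indeed, for $x\in\mathcal A(I_3')$, relation (2) shows that $W_j^*xW_j$ commutes with $\mathcal A(I_3)$. So $x\mapsto W_j^*xW_j$ maps $\mathcal A(I_3')$ into itself. It is a normal unital completely positive left inverse of $\sigma_j$, hence equals $\Phi_{\sigma_j}$. The second case is proved in the same way.

**Lemma 4.** $W_j^*V_lW_j=\lambda_{jl}V_l$.

*Proof.* We have $V_lW_j=\rho_l\bar\rho_l(W_j)V_l=\rho_l(W_j)V_l$. Use the convention that $\varepsilon$ is trivial when its first argument is localized to the right of the second. Then $\varepsilon(\bar\sigma_j,\rho_l)=\varepsilon(\rho_l,\sigma_j)=1$. Naturality of the braiding gives

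$$\rho_l(W_j)=\varepsilon(\sigma_j\bar\sigma_j,\rho_l)W_j=\varepsilon(\rho_l,\sigma_j)\varepsilon(\sigma_j,\rho_l)W_j.$$

The monodromy operator on the right lies in $\mathcal A(I_3')$. Now apply (6) and (R7). ∎

**Lemma 5.** *Suppose that $I_1=(-1,1)$, $I_3'=(-R,R)$ and $\varphi=\omega_{I_1}\otimes\omega_{I_3}$. For any isometry $W_j$ satisfying (2), the functional $n\mapsto\langle\Omega,nW_j\Omega\rangle$ on $N$ satisfies*

$$\|\langle\Omega,\,\cdot\,W_j\Omega\rangle\|_{\varphi,\varphi_j}^2=Z_j(2\log R),$$

*as an equality in $(0,\infty]$.*

*Proof.* Write $I=I_1$ and $J=I_3'$, and let $\Delta_I,\Delta_J$ be the operators of (R2) for $\sigma_j$. By (6), the vector $W_j\Omega$ induces faithful states on $\mathcal A(I_3)$ and on its commutant. So it is cyclic and separating for $\mathcal A(I_3)$.

For $x\in\mathcal A(I_1)$ and $y\in\mathcal A(I_3)$, put

$$p_x=\Delta_I^{1/4}x^*\Omega,\qquad q_y=\Delta_J^{-1/4}yW_j\Omega.$$

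By (1), (6) and (R2), these vectors are defined, each family is dense in $H$, and

$$\|x\|_{\omega_{I_1},\,\omega_{I_1}\circ\Phi_{\sigma_j}}=d_j^{-1/4}\|p_x\|,\qquad\|y\|_{\omega_{I_3},\,\omega_{I_3}\circ\Phi_{\bar\sigma_j}}=d_j^{1/4}\|q_y\|.$$

On the algebraic tensor product, $\|\cdot\|_{\varphi,\varphi_j}$ is the Hilbert tensor product of these two norms. The powers of $d_j$ cancel. By Kaplansky's density theorem, the dual norm of a normal functional can be computed on the algebraic tensor product.

By (R3),

$$\langle\Omega,xyW_j\Omega\rangle=\langle x^*\Omega,yW_j\Omega\rangle=\langle\Delta_J^{1/4}\Delta_I^{-1/4}p_x,\,q_y\rangle.$$

So the dual norm is the Hilbert–Schmidt norm of $\Delta_J^{1/4}\Delta_I^{-1/4}$. By (R3) again, its square is $\operatorname{Tr}_jR^{-2L_0}$. ∎

## 6. Two vacua related by imaginary time

Fix $a,b>0$ and put

$$\beta=2\pi b/a,\qquad\tilde\beta=2\pi a/b=4\pi^2/\beta.$$

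The following construction models the boundary of a rectangle, and the two ways to extend the rectangle to an infinite strip.

### The circle and three vector fields

Glue a circle $C_{a,b}$ from four closed intervals $\bar I_k=[0,\infty]$, each with a coordinate $u$. In the positive direction, $u$ increases on the odd intervals and decreases on the even ones. Define the smooth structure at the junctions by the coordinate $r$ in this table.

| Junction | Odd side | Even side |
|---|---|---|
| $u=0$ | $r=au$ | $r=-bu$ |
| $u=\infty$ | $r=-a/u$ | $r=b/u$ |

Identify $C_{a,b}$ with $S^1$ by a fixed orientation-preserving smooth diffeomorphism. The field $f=u\partial_u$ equals $\pm r\partial_r$ at the junctions, so it is admissible. We use the notation of §4 for this $f$.

With $\epsilon_1=\epsilon_2=1$ and $\epsilon_3=\epsilon_4=-1$, define two more fields on $I_k$:

$$v=\frac{\epsilon_k}{a}(1-u^2)\partial_u,\qquad w=\frac{\epsilon_k}{a}(1+u^2)\partial_u\qquad(k\text{ odd}),$$

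$$v=\frac{\epsilon_k}{b}(1+u^2)\partial_u,\qquad w=\frac{\epsilon_k}{b}(1-u^2)\partial_u\qquad(k\text{ even}).$$

Near a junction, up to a common sign, $v$ equals $(1-r^2/a^2)\partial_r$ on the odd side and $(1+r^2/b^2)\partial_r$ on the even side. The same holds for $w$, with the signs of the quadratic terms reversed. So $v$ and $w$ are $C^1$ and piecewise smooth, and their norms $\|\cdot\|_{3/2}$ are finite.

The flow of $f$ is $u\mapsto e^tu$. It multiplies $\partial_u$ by $e^t$ and $u^2\partial_u$ by $e^{-t}$. Therefore

$$\operatorname{Exp}(tf)_*v=(\cosh t)\,v+(\sinh t)\,w.\tag{7}$$

### The two vacua

Let $R=e^{\pi b/a}$, and define an orientation-preserving homeomorphism $G=G_{a,b}:C_{a,b}\to\mathbb R\cup\{\infty\}$ by

$$G(u)=\begin{cases}(u-1)/(u+1)&\text{on }I_1,\\ \exp\big(\tfrac{2b}{a}\operatorname{arccot}u\big)&\text{on }I_2,\\ R(1+u)/(1-u)&\text{on }I_3,\\ -\exp\big(\tfrac{2b}{a}\arctan u\big)&\text{on }I_4.\end{cases}$$

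Differentiating on each interval gives

$$G_*v=-\tfrac2a\,x\partial_x.$$

Near a junction this reads $G'=-2G/(av)$, where $v$ is $C^1$ and neither $v$ nor $G$ vanishes. Hence $G$ is a piecewise smooth $C^2$ diffeomorphism, so $G\in\mathcal D$.

We have $G(I_1)=(-1,1)$ and $G(I_3)'=(-R,R)$. On $I_1$ and $I_3$ the map $G$ is Möbius in $u$, so it carries $f$ to $\delta_{G(I_1)}$ and $\delta_{G(I_3)}$ respectively.

Let $\iota:C_{a,b}\to C_{b,a}$ send $I_{k+1}$ to $I_k$ by $u\mapsto1/u$. It preserves the coordinates $r$, so it is smooth. It carries $-f$ and $w$ to the fields $f$ and $v$ of $C_{b,a}$. Hence $\tilde G=G_{b,a}\circ\iota\in\mathcal D$ has the properties above with $(I_1,I_3,f,v,a,b)$ replaced by $(I_2,I_4,-f,w,b,a)$. Put

$$\xi=U(G)^*\Omega,\qquad\tilde\xi=U(\tilde G)^*\Omega.$$

**Lemma 6.** *As functionals on $N$ and on $M$ respectively,*

$$\|\langle\xi,\,\cdot\,W_j\xi\rangle\|^2_{\varphi,\varphi_j}=Z_j(\beta),\qquad\|\langle\tilde\xi,\,\cdot\,V_j\tilde\xi\rangle\|^2_{\psi,\psi_j}=Z_j(\tilde\beta).$$

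*Proof.* On each $I_k$, the map $G$ agrees with a smooth diffeomorphism $G_k$. By Lemma 1(b), $\operatorname{Ad}U(G)$ agrees with $\operatorname{Ad}U(G_k)$ on $\mathcal A(I_k)$. So it carries $\varphi$ to $\omega_{G(I_1)}\otimes\omega_{G(I_3)}$.

It also carries $\sigma_j|_{\mathcal A(I_1)}$ and $\bar\sigma_j|_{\mathcal A(I_3)}$ to their conjugates by $U(G_1)$ and $U(G_3)$. By covariance (R1), these conjugates are DHR endomorphisms in the same sectors.

The isometry $U(G)W_jU(G)^*$ has the corresponding intertwining property on each of the four interval algebras. By strong additivity it satisfies (2). Lemma 5 now gives the first equality, since $2\log R=\beta$. The second follows in the same way from $\tilde G$. ∎

**Lemma 7.** *If $\xi\in\operatorname{dom}D^{-1/4}$, then $D^{-1/4}\xi=C\tilde\xi$ for a scalar $C\ne0$. Moreover,*

$$|C|^4=\mu^{-1/2}e^{c\,\Theta(a,b)},$$

*where $\Theta(a,b)\in\mathbb R$ is independent of the net.*

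*Proof.* By (3) and the hypothesis, $\xi(z)=e^{izT(f)}\xi$ is continuous on the strip $-\pi/2\le\operatorname{Im}z\le0$ and holomorphic inside it.

Since $G_*v$ is a Möbius field, $T(G_*v)\Omega=0$. Apply Lemma 1(a) to this field and to $\operatorname{Exp}(tf)\circ G^{-1}$. By (7), for real $t$ the vector $\xi(t)$ is an eigenvector of $T((\cosh t)v+(\sinh t)w)$.

For finite-energy vectors $\zeta_1,\zeta_2$, it follows that

$$\Big(\cosh z\,\langle T(v)\zeta_1,\xi(z)\rangle+\sinh z\,\langle T(w)\zeta_1,\xi(z)\rangle\Big)\langle\zeta_2,\xi(z)\rangle$$

is symmetric in $\zeta_1,\zeta_2$ when $z$ is real. By analyticity it is symmetric on the whole strip. At $z=-i\pi/2$, with $\xi'=\xi(-i\pi/2)\neq0$, this says

$$\langle T(w)\zeta_1,\xi'\rangle\langle\zeta_2,\xi'\rangle=\langle T(w)\zeta_2,\xi'\rangle\langle\zeta_1,\xi'\rangle.$$

Fix $\zeta_2$ with $\langle\zeta_2,\xi'\rangle\ne0$. Essential self-adjointness (R4) then shows that $\xi'$ is an eigenvector of $T(w)$.

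By Lemma 1(a), $T(w)$ differs by a constant from $U(\tilde G)^*T(-\frac2bx\partial_x)U(\tilde G)$. The only eigenvectors of that operator are the multiples of $\tilde\xi$. This proves the first assertion.

Finally, (3) gives

$$|C|^4=e^{-\kappa(f)}\,\|e^{\pi T(f)/2}U(G)^*\Omega\|^4.$$

The logarithm of the last norm is universal by Lemma 1(a) and (c). Lemma 2 completes the proof. ∎

## 7. Proof of the Theorem

The vector $\Omega$ is cyclic and separating for $N$, so we may identify $H$ with $L^2(N)$. Then $N'$ consists of the right multiplications $n^\circ:\zeta\mapsto\zeta n$. Define a state on $N$ by $\nu(n)=\hat\psi(n^\circ)$. In this picture,

$$D_j^{it}\zeta=\varphi_j^{it}\zeta\nu^{-it},\qquad\|n^\circ\|_{\hat\psi,\hat\psi}=\|\nu^{1/4}n\nu^{1/4}\|_2,$$

and $D_0=D$.

**Lemma 8.** *Let $\zeta\in L^2(N)$.*

(a) *If $\langle\zeta,\cdot\,\zeta\rangle$ is bounded on $N$ for $\|\cdot\|_{\varphi,\varphi}$, then $\zeta\in\varphi^{1/4}L^4(N)$. If it is bounded on $N'$ for $\|\cdot\|_{\hat\psi,\hat\psi}$, then $\zeta\in L^4(N)\nu^{1/4}$.*

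(b) *For $X\in L^4(N)$, the vector $\varphi_j^{1/4}X$ lies in $\operatorname{dom}D_j^{-1/4}$, and $D_j^{-1/4}(\varphi_j^{1/4}X)=X\nu^{1/4}$.*

*Proof.* (a) By the Riesz theorem there is $e\in L^2(N)$ with

$$\operatorname{tr}(\zeta\zeta^*n)=\operatorname{tr}(e\,\varphi^{1/4}n\varphi^{1/4})\qquad(n\in N).$$

The set $\varphi^{1/4}N_+\varphi^{1/4}$ is dense in the self-dual cone $L^2(N)_+$, so $e\ge0$. Thus $\zeta\zeta^*=\zeta_0\zeta_0^*$ with $\zeta_0=\varphi^{1/4}e^{1/2}$. Polar decomposition gives $\zeta=\zeta_0u$ for a partial isometry $u\in N$, and $e^{1/2}u\in L^4(N)$. The second assertion follows by applying this argument to $\zeta^*$ and $\nu$.

(b) The vectors $\varphi_j^{1/2}n$ form a core for $D_j^{-1/4}$, which maps them to $\varphi_j^{1/4}n\nu^{1/4}$. Cyclicity of the trace gives

$$\langle\varphi_j^{1/4}n\nu^{1/4},\varphi_j^{1/4}X\rangle=\langle\varphi_j^{1/2}n,X\nu^{1/4}\rangle.$$

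The claim follows from self-adjointness. ∎

**Step 1: the vacuum.** By (R5), Lemma 6 for $j=0$, and Lemma 8(a), there is $X\in L^4(N)$ with $\xi=\varphi^{1/4}X$. By Lemma 8(b), the hypothesis of Lemma 7 holds. So

$$\xi=\varphi^{1/4}X,\qquad X\nu^{1/4}=D^{-1/4}\xi=C\tilde\xi.\tag{8}$$

**Step 2: an orthogonal decomposition of $N'$.** We claim that the sum $N'=\sum_lMV_l$ of (R6) is orthogonal for $\|\cdot\|_{\hat\psi,\hat\psi}$, and that

$$\|mV_l\|_{\hat\psi,\hat\psi}=d_l^{-1/2}\|m\|_{\psi,\psi_l}\qquad(m\in M).\tag{9}$$

Let $\Psi$ and $\hat\Delta$ be the GNS vector and modular operator of $\hat\psi$. The modular group of $\hat\psi$ is $\operatorname{Ad}D^{-it}$, which preserves each $MV_l$ by (5).

The endomorphisms $\vartheta_l=\rho_l\otimes\bar\rho_l$ of $M$ are irreducible and pairwise inequivalent. The element $E(V_lV_{l'}^*)$ intertwines $\vartheta_{l'}$ with $\vartheta_l$, so it vanishes for $l\ne l'$. Hence the spaces $(MV_l)^*\Psi$ are mutually orthogonal, and their closures reduce $\hat\Delta$. Since $\|y\|_{\hat\psi,\hat\psi}=\|\hat\Delta^{1/4}y^*\Psi\|$ for $y\in N'$, orthogonality follows.

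The map $m\mapsto E(V_l^*mV_l)$ is a normal unital completely positive left inverse of $\vartheta_l$. By uniqueness it equals $\Phi_{\rho_l}\otimes\Phi_{\bar\rho_l}$. So $m\psi_l^{1/2}\mapsto mV_l\Psi$ extends to an isometry defined on $L^2(M)$. By (5), this isometry intertwines the group $\zeta\mapsto d_l^{-2it}\psi^{it}\zeta\psi_l^{-it}$ with $\hat\Delta^{it}$. It therefore intertwines the fourth roots of the corresponding positive operators, which gives (9).

**Step 3: convergence.** Consider the functionals

$$F(y)=\langle\tilde\xi,y\tilde\xi\rangle,\qquad F_j(y)=\langle W_j\tilde\xi,yW_j\tilde\xi\rangle\qquad(y\in N').$$

By (8),

$$|C|^2F(n^\circ)=\operatorname{tr}(X^*X\,\nu^{1/4}n\nu^{1/4}).\tag{10}$$

So $F$ is bounded for $\|\cdot\|_{\hat\psi,\hat\psi}$. By (9) and Lemma 6, its restriction to $MV_l$ has squared norm $d_lZ_l(\tilde\beta)$. Hence $Z_l(\tilde\beta)<\infty$ for every $l$. Since $\tilde\beta>0$ is arbitrary, all characters converge absolutely and are holomorphic on the upper half-plane.

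Because $W_j$ commutes with $M$, Lemma 4 gives $F_j=\lambda_{jl}F$ on $MV_l$. So $F_j$ is bounded too, and in the dual Hilbert space

$$\langle F,F_j\rangle=\sum_l\lambda_{jl}\,d_l\,Z_l(\tilde\beta).\tag{11}$$

**Step 4: the trace identity.** By Lemma 8(a), there is $Y\in L^4(N)$ with $Y\nu^{1/4}=d_j^{1/2}CW_j\tilde\xi$. Thus

$$d_j|C|^2F_j(n^\circ)=\operatorname{tr}(Y^*Y\,\nu^{1/4}n\nu^{1/4}).\tag{12}$$

By (4), (8) and Lemma 8(b),

$$D_j^{-1/4}W_j\xi=d_j^{1/2}W_jD^{-1/4}\xi=Y\nu^{1/4}=D_j^{-1/4}(\varphi_j^{1/4}Y).$$

Since $D_j^{-1/4}$ is injective, $W_j\xi=\varphi_j^{1/4}Y$. Consequently,

$$\langle\xi,nW_j\xi\rangle=\operatorname{tr}(YX^*\,\varphi^{1/4}n\varphi_j^{1/4})\qquad(n\in N).$$

The space $\varphi^{1/4}N\varphi_j^{1/4}$ is dense in $L^2(N)$, so Lemma 6 gives $Z_j(\beta)=\|YX^*\|_2^2$. The space $\nu^{1/4}N\nu^{1/4}$ is also dense. Hence (10) and (12) give

$$Z_j(\beta)=\operatorname{tr}(X^*X\,Y^*Y)=d_j|C|^4\langle F,F_j\rangle.$$

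Insert (11), (R7) and Lemma 7. All the $Z_l$ are real, so the possible complex conjugation in (R7) does not matter. We obtain

$$Z_j(\beta)=e^{c\,\Theta(a,b)}\sum_lS_{jl}\,Z_l(\tilde\beta).\tag{13}$$

**Step 5: the constant.** The number $\Theta(a,b)$ is the same for all completely rational nets. For the $E_8$ net, (R8) says that $e^{\beta/3}Z_0(\beta)=e^{\tilde\beta/3}Z_0(\tilde\beta)$. Comparison with (13) gives $\Theta(a,b)=(\tilde\beta-\beta)/24$. Therefore, for every completely rational net,

$$e^{c\beta/24}Z_j(\beta)=\sum_lS_{jl}\,e^{c\tilde\beta/24}Z_l(\tilde\beta).$$

This is the asserted identity at $\tau=ia/b$. Both sides of that identity are holomorphic in $\tau$, so it holds on the whole upper half-plane. ∎

## 8. Proof of the Corollary

1. A vector of zero energy is Möbius invariant and generates a copy of the vacuum representation. Hence $Z_l(\tilde\beta)\to\delta_{l0}$ as $\tilde\beta\to\infty$. Now use the last displayed formula, with $\tilde\beta=4\pi^2/\beta$ and $S_{j0}=d_j/\sqrt\mu$.

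2. The vector $\chi=(\chi_j)$ satisfies $\chi(\tau+1)=\mathsf T\chi(\tau)$, where $\mathsf T=e^{-2\pi ic/24}\operatorname{diag}(\theta)$. The maps $\tau\mapsto-1/\tau$ and $\tau\mapsto-1/(\tau+1)$ have orders two and three. So the Theorem gives $S^2\chi=\chi$ and $(S\mathsf T)^3\chi=\chi$. Since $\chi\ne0$, (R7) gives the formula for $e^{2\pi ic/8}$. The normalized Gauss sum of a modular tensor category is a root of unity, by Vafa's theorem [BK, §3.1]. Hence $c\in\mathbb Q$.

3. If $\mu=1$, the vacuum is the only sector, and part 2 gives $c\in8\mathbb Z$. The function $\eta^c\chi_0$ is then a convergent power series in $e^{2\pi i\tau}$. By the Theorem it has weight $c/2$ under $\tau\mapsto-1/\tau$. ∎
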